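\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{conventions}[proposition]{Conventions}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\inv}{\mathcal{Z}}
\newcommand{\ring}{\mathcal{R}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

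\title{Holonomy invariants of cusped $3$-manifolds and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the holonomy invariants of every cusped hyperbolic $3$-manifold $M$, defined as state sums on a geometric triangulation, grow at least at the rate given by its volume.
For each flattened boundary-parabolic holonomy and every large $N$, the invariant has size at least $N^{-C}e^{N\Vol(M)/2\pi}$ at one of the roots of unity $\exp(-2\pi iN/(hN+1))$, where $h$ runs over a fixed finite list.
At $\exp(2\pi i/N)$ the same rate is reached by one of finitely many descendants, for arbitrary holonomy.
Both bounds come from a quantum Bezoutian of the gluing equations.
It also shows that state sums with different holonomies are orthogonal at every root of unity, with norm-square the one-loop determinant.
\end{abstract}

\maketitle
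\tableofcontents

\section{Introduction}
Let $M$ be an oriented cusped hyperbolic $3$-manifold of finite volume.
A \emph{quantum holonomy invariant} of $M$ is a number attached to a root of unity and to a flat $\mathfrak{sl}_2(\C)$-connection on $M$.
McPhail-Snyder \cite{MS1} proved that at a fourth root of unity the quantum double of the invariant of \cite{BGPR} is a Reidemeister torsion.
He pointed to roots of large order, where the volume conjecture is formulated, as the case one would like to reach.
There the invariants are expected to grow exponentially at a rate fixed by $\Vol(M)$, whichever connection is used \cite{GZ,BWY,MS2}.

In this paper we prove lower bounds with this rate for every $M$.
We work with the invariants built from an ideal triangulation and the cyclic quantum dilogarithm.
Such invariants go back to Kashaev and to Baseilhac and Benedetti \cite{BB}, and we use the formula of Dimofte and Garoufalidis \cite{DG2}.

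The definitions are in \S\ref{sec:sums}, and for now we only fix notation.
If the triangulation has $n$ tetrahedra, a holonomy is described by shapes $z_1,\dots,z_n$ together with a choice of logarithms, which we call a \emph{log-shape} $p$.
Its \emph{defect} measures the failure of the logarithmic edge and cusp equations.
In particular, a log-shape of defect zero is a boundary-parabolic holonomy with a flattening, and the complete structure is an example.
For $\tau\in\Q$ we write $\inv_\tau(p)$ for the invariant at $q=e^{2\pi i\tau}$.
Inserting a monomial with exponent $m\in\Z^n$ into the state sum gives the \emph{descendant} $\inv_\tau(p;m)$, and there is a mirror version $\inv^\vee_\tau(p;m)$.

\subsection{Orthogonality at every root of unity}
Our first result pairs the theory with its mirror and obtains a determinant, whatever the order of $q$.

\begin{bigtheorem}\label{thm:orth}
There is an explicit Laurent polynomial
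\[
\Omega=\sum_{m,m'}\Omega_{m,m'}(q)X^mY^{m'}\in\Z[q^{\pm1},X_1^{\pm1},\dots,X_n^{\pm1},Y_1^{\pm1},\dots,Y_n^{\pm1}]
\]
such that, for every $\tau\in\Q$ and all log-shapes $p,p'$ with the same defect,
\[
\sum_{m,m'}\Omega_{m,m'}(q)\,\inv_\tau(p;m)\,\inv^\vee_\tau(p';m')=
\begin{cases}
D^{2n}\det\bigl(Q+\diag\frac1{z_j-1}\bigr)&\text{if }p=p',\\
0&\text{if their shapes differ.}
\end{cases}
\]
\end{bigtheorem}

Here $Q$ is the matrix of the gluing equations and $D$ is an integer that clears denominators (Definition \ref{def:datum}).
Up to a constant and a monomial in $z_j$ and $1-z_j$, the determinant is the one-loop invariant of \cite{DG1}.
That invariant is conjectured there to be the adjoint Reidemeister torsion; see \cite{DGY} for the fibered case.
Garoufalidis and Zagier \cite{GZ} found quadratic relations of this kind in examples.

We call $\Omega$ the \emph{quantum Bezoutian}.
From now on $\mathcal E\subset\Z^n$ is the finite set of exponents of $X$ that occur in it, and $R=|\mathcal E|$.

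\subsection{The volume is a lower bound}
Now take the triangulation to be geometric.
By a theorem of Ge \cite{Ge} this is always possible.
Our main result concerns the invariants themselves, with no descendants.

\begin{bigtheorem}\label{thm:volume}
Let $H$ be any set of $R+1$ integers, and let $H^+$ be the set of positive differences of elements of $H$.
There is a constant $C$ such that, for every log-shape $p$ of defect zero and all sufficiently large $x\in\Q$,
\[
\max_{h\in H^+}\bigl|\inv_{-x/(hx+1)}(p)\bigr|\ \ge\ x^{-C}\,e^{x\Vol(M)/2\pi}\,\bigl|\inv_{-x}(p)\bigr|.
\]
\end{bigtheorem}

For example, we can take $H^+=\{d,2d,\dots,Rd\}$ for any $d\ge1$.
When $x=N$ is an integer the last factor is a nonzero constant, so the invariants are exponentially large.
The exponent is exactly the one predicted at these roots of unity by the generalized quantum modularity conjecture of \cite{GZ}.

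\begin{corollary}\label{cor:gaps}
Let $p$ have defect zero and let $d\ge1$.
The positive multiples $h$ of $d$ for which
\[
\limsup_{N\to\infty}\frac{2\pi}N\log\bigl|\inv_{-N/(hN+1)}(p)\bigr|\ge\Vol(M)
\]
form an infinite set with bounded gaps.
\end{corollary}

If we allow descendants, we can use the root $e^{2\pi i/N}$ and drop the hypothesis on the holonomy.
The polynomial loss also disappears.

\begin{bigtheorem}\label{thm:desc}
For every log-shape $p$ there is a constant $C$ such that, for all sufficiently large $x\in\Q$,
\[
\max_{m\in\mathcal E}\bigl|\inv_{1/x}(p;m)\bigr|\ \ge\ C^{-1}e^{x\Vol(M)/2\pi}\,\bigl|\inv_{-x}(p)\bigr|.
\]
\end{bigtheorem}

Neither theorem requires the holonomy to be isolated or the denominator of $x$ to be bounded.
Both hold for $\operatorname{PGL}_k(\C)$ as well, with $\binom{k+1}3\Vol(M)$ in place of $\Vol(M)$ (Remark \ref{rem:rank}).

\subsection{Growth from decay}
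The difficulty in bounding a state sum from below is cancellation.
One usually rewrites the sum as a family of integrals and then tries to show that a single saddle point dominates; see \cite{MS3} for this approach to holonomy invariants.

We instead pair the state sum with a state integral.
The Bezoutian evaluates the pairing exactly: the answer is the invariant at a modular transform of $\tau$ (Theorem \ref{thm:reproducing}).
By convexity the state integral is exponentially \emph{small}, so some descendant must be exponentially \emph{large}.
Thus we only ever need upper bounds on integrals.
Since at most $R$ descendants occur, $R+1$ such identities let us eliminate all of them, which gives Theorem \ref{thm:volume}.

\subsection{Related work}
To our knowledge, growth of holonomy invariants at the volume rate has previously been established only in special cases, such as the figure-eight knot complement \cite{BWY,BBA}.

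The construction of $\Omega$ is a difference analogue of the classical Bezoutian of a system of equations.
It belongs with the twisted period relations of Cho and Matsumoto \cite{CM} and their $q$-hypergeometric version due to Tarasov \cite{Tar}.
Our integrals are variants of those of Andersen and Kashaev \cite{AK}.
We estimate them by the convexity argument used for such integrals in \cite{BGP,BW}.
Garoufalidis and Kashaev \cite{GK} evaluated one-dimensional state integrals at rational points as sums, over all holonomies, of products of two state sums.
Theorem \ref{thm:reproducing} can be seen as an inversion of their formula which isolates a single holonomy and works in any dimension.

\subsection{Limitations and future directions}
We do not prove the full volume conjecture for holonomy invariants.
First, we give no matching upper bound.
Second, we cannot prescribe $h$ in Theorem \ref{thm:volume}.
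The usual conjecture concerns $h=1$, since $-N/(N+1)\equiv1/(N+1)$ modulo $\Z$, and at that root we need the descendants of Theorem \ref{thm:desc}.
Descendants depend on the triangulation.
Finally, we do not identify the state sums with the $R$-matrix invariants of \cite{BGPR,MS2}.

\subsection{Overview of the paper}
\begin{description}
\item[Section 2] We define gluing data and their state sums.
\item[Section 3] We construct $\Omega$ and prove Theorem \ref{thm:orth}.
\item[Section 4] We estimate a family of state integrals and pair them with the state sums.
\item[Section 5] We deduce Theorems \ref{thm:volume} and \ref{thm:desc}.
\item[Appendix A] We collect the facts we need about Faddeev's quantum dilogarithm.
\end{description}

\section{Triangulations and state sums}\label{sec:sums}

\begin{conventions}
We write $\e(x)=e^{2\pi ix}$, applied to vectors entry by entry, and $e_1,\dots,e_n$ for the standard basis of $\Z^n$.
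The symbol $(x;q)_k$ is defined for all $k\in\Z$ by $(x;q)_0=1$ and $(x;q)_{k+1}=(1-q^kx)(x;q)_k$.
Thus $(qx;q)_{-k}=1/(x;q^{-1})_k$.
For a shape $z$ we put $z''=1-z^{-1}$.
Fractions are in lowest terms, with positive denominator.
\end{conventions}

\subsection{Gluing data}
\begin{definition}\label{def:datum}
A \emph{gluing datum} is a symmetric rational $n\times n$ matrix $Q$, a vector $\beta\in\Q^n$, and an integer $D\ge1$ such that $DQ$ is integral and $D^2Q_{jj}+D\beta_j\in2\Z$ for all $j$.
It is \emph{positive} if there are $\zeta_1,\dots,\zeta_n$ in the upper half-plane whose principal logarithms satisfy
\begin{equation}\label{eq:positive}
Q\log\zeta+\log\zeta''=\pi i\beta.
\end{equation}
Its \emph{volume} is then $V=\sum_j\mathrm D_2(\zeta_j)$, where $\mathrm D_2(z)=\im\Li_2(z)+\log|z|\arg(1-z)$ is the Bloch--Wigner function.
\end{definition}

Any $Q$ and $\beta$ admit such a $D$.
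Set $L=D\Z^n$.
The conditions on $D$ say that
\begin{equation}\label{eq:parity}
Qk\in\Z^n,\quad\text{and } k\cdot Qk,\ \beta\cdot k\text{ are integers of equal parity}\qquad(k\in L).
\end{equation}

\begin{proposition}\label{prop:datum}
Every oriented cusped hyperbolic $3$-manifold $M$ of finite volume has a triangulation whose gluing equations form a positive datum with $V=\Vol(M)$.
\end{proposition}
\begin{proof}
By \cite[Theorem 1.1]{Ge}, the complete structure has a finite ideal triangulation whose shapes $\zeta_j$ all lie in the upper half-plane.
Take a maximal independent set of edge equations, together with the equation of one peripheral curve on each cusp.
These read $A\log\zeta+B\log\zeta''=\pi i\nu$ for integer $n\times n$ matrices $A,B$ and some $\nu\in\Z^n$.
By \cite{NZ}, the matrix $(A\,|\,B)$ has rank $n$ and $AB^T$ is symmetric.

The row space is therefore Lagrangian, so it is transverse to some coordinate Lagrangian.
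In other words, we can choose one column from each pair $A_j,B_j$ and obtain a basis.
Relabeling the $j$th tetrahedron so that its shape is $\zeta_j''$ replaces the column $B_j$ by $-A_j$.
Hence we may assume that $B$ is invertible over $\Q$, as in \cite{DG1}.
Now set $Q=B^{-1}A$ and $\beta=B^{-1}\nu$.
\end{proof}

We will prove Theorem \ref{thm:orth} for every gluing datum, and Theorems \ref{thm:volume} and \ref{thm:desc} for every positive one, with $V$ in place of $\Vol(M)$.

\begin{remark}\label{rem:rank}
The $\operatorname{PGL}_k(\C)$ gluing equations of \cite{GGZ} have $\binom{k+1}3$ shapes for each tetrahedron.
Setting all of these equal to the shape of that tetrahedron gives a boundary-unipotent solution.
Together with the cusp equations of one curve per cusp, the equations again span a Lagrangian \cite{GZi}.
The same proof then gives a positive datum of volume $\binom{k+1}3\Vol(M)$.
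\end{remark}

\begin{definition}
A \emph{log-shape} is a pair $p=(a,b)\in\C^n\times\C^n$ with $\e(a_j)+\e(b_j)=1$ for all $j$.
Its \emph{shapes} are $z=\e(-a)$, so that $z''=\e(b)$.
Its \emph{defect} is
\[
\lambda=b-Qa-\beta/2.
\]
\end{definition}

Note that $a_j\notin\Z$.
Shapes that satisfy the edge equations determine a representation $\pi_1(M)\to\operatorname{PSL}_2(\C)$.
If $\lambda=0$ they satisfy the edge equations and the chosen cusp equations.
Conversely, if $(A\,|\,B):\Z^{2n}\to\Z^n$ is onto, every solution of these equations has logarithms of defect zero.
By \eqref{eq:positive} the complete structure always does.

\subsection{The invariants}
Let $\tau=P/N$ and $q=\e(\tau)$, and let $p$ be a log-shape.
For $k\in L$ define
\begin{gather*}
f_\tau(k)=\e\Bigl(\frac\tau2\,k\cdot Qk+\frac{\tau-1}2\,\beta\cdot k+\frac{k\cdot(Qa+\lambda)}N\Bigr)\prod_{j=1}^n\frac1{(q\,\e(a_j/N);q)_{k_j}},\\
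X(k)=\e\Bigl(\frac{a/N+\tau k}D\Bigr)\in(\C^\times)^n.
\end{gather*}

\begin{lemma}\label{lem:summand}
Both $f_\tau(k)$ and $X(k)$ depend only on $k$ modulo $NL$ and on $\tau$ modulo $\Z$.
Moreover
\begin{equation}\label{eq:frec}
f_\tau(k-De_j)=\kappa_j\,\rho_j(X(k))\,f_\tau(k),
\end{equation}
where
\[
\rho_j(X)=(X_j^D;q^{-1})_D\prod_{t=1}^nX_t^{-D^2Q_{jt}},\qquad
\kappa_j=\e\Bigl(\frac\tau2D^2Q_{jj}-\frac{\tau-1}2D\beta_j-\frac{D\lambda_j}N\Bigr).
\]
\end{lemma}
\begin{proof}
Let $\gamma\in L$, and replace $k$ by $k+N\gamma$.
The denominator is multiplied by $\prod_j(1-\e(a_j))^{\gamma_j}=\e(b\cdot\gamma)$.
Since $Qa+\lambda=b-\beta/2$, the whole summand is multiplied by
\[
\e\bigl(P\,k\cdot Q\gamma+\tfrac12PN\,\gamma\cdot Q\gamma+\tfrac12(P-N-1)\,\beta\cdot\gamma\bigr).
\]
This equals $1$ by \eqref{eq:parity}, because $(P-1)(N+1)$ is even.
Periodicity in $\tau$ also follows from \eqref{eq:parity}.
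The remaining claims are immediate from the definitions.
\end{proof}

The normalizing factor is
\[
\mathcal N_\tau(a)=\e\Bigl(\frac{\beta\cdot a}{2N}\Bigr)\prod_{j=1}^n\Delta_\tau(a_j),\qquad
\Delta_\tau(\alpha)=\prod_{s=1}^{N-1}\bigl(1-q^{-s}\e(\alpha/N)\bigr)^{s/N}.
\]
To fix branches, choose for each $j$ a path in $\C\setminus\Z$ from the upper half-plane to $a_j$.
Every multivalued function of $a_j$ below is continued from its principal branch along this path.
The absolute value of $\mathcal N_\tau(a)$ does not depend on the choice.

\begin{definition}\label{def:inv}
For $m\in\Z^n$, set
\begin{align*}
\inv_\tau(p;m)&=\frac{\mathcal N_\tau(a)}{N^{n/2}}\sum_{k\in L/NL}f_\tau(k)\,X(k)^m,\\
\inv^\vee_\tau(p;m)&=\frac{\mathcal N_\tau(a)^{-1}}{N^{n/2}}\sum_{k\in L/NL}\frac{X(k)^m}{f_\tau(k)\prod_j(X_j(k)^D;q^{-1})_D}.
\end{align*}
The \emph{holonomy invariant} is $\inv_\tau(p)=\inv_\tau(p;0)$.
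\end{definition}

For $\tau\in\Z$ we have $\inv_\tau(p)=\e(\beta\cdot a/2)\ne0$.
Replacing $k$ by $-k$ turns $\inv^\vee_\tau$ into a sum of the same kind at $q^{-1}$, which is why we call it the mirror.
When $D=1$ it is a nonzero multiple of $\inv_{-\tau}(p;m+\beta)$.

\begin{remark}
Suppose that $B$ is unimodular, $D=1$ and $\lambda=0$.
Up to a root of unity, the level $N$ invariant of \cite[Definition 2.1]{DG2} is then
\[
\inv_{1/N}(p)\big/\sqrt{\det(A\diag z''+B\diag z^{-1})}.
\]
For other $B$, we follow \cite{GY} in summing over a sublattice; that paper also discusses topological invariance, which we do not use.
By Lemma \ref{lem:summand}, $\inv_\tau(p)$ is the same for all choices of $D$ prime to $N$.
If $x$ is an integer and $H\subset D\Z$, all the orders in Theorem \ref{thm:volume} are prime to $D$.
\end{remark}

\section{The quantum Bezoutian}

\subsection{Construction}
For $0\le t\le n$, let $\ring_t$ be the ring of integer Laurent polynomials in $q$, $X_1,\dots,X_n$ and $Y_1,\dots,Y_t$, with all the elements $1-q^sX_j^D$ and $1-q^sY_j^D$ $(s\in\Z)$ inverted.
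In formulas in $\ring_t$ we read $Y_j$ as $X_j$ for $j>t$.
Put
\[
\xi_t=Y_t/X_t-1.
\]
Setting $Y_t=X_t$ gives a surjection $\ring_t\to\ring_{t-1}$ with kernel $\xi_t\ring_t$.
Define operators on $\ring_t$ by
\[
T_jF=\frac{\rho_j(X)}{\rho_j(Y)}\;F\big|_{X_j\mapsto q^{-1}X_j,\ Y_j\mapsto q^{-1}Y_j},\qquad j=1,\dots,n.
\]
These substitutions fix every ratio $Y_s/X_s$.
Hence the $T_j$ commute with each other and with multiplication by $\xi_t$.
They also commute with the surjections.

Let $K_t=\ring_t\otimes\bigwedge(\theta_1,\dots,\theta_n)$ be the Koszul complex with differential $d=\sum_j\theta_j(T_j-1)$.
We obtain short exact sequences of complexes
\begin{equation}\label{eq:ses}
0\to K_t\xrightarrow{\ \xi_t\ }K_t\to K_{t-1}\to0.
\end{equation}
On $\ring_0$ the factor $\rho_j(X)/\rho_j(Y)$ equals $1$, so $\eta_0=1$ is a cocycle.
We apply the connecting maps of \eqref{eq:ses} to it in turn.

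\begin{definition}
Regard $\eta_{t-1}$ as an element of $K_t$ by the inclusion $\ring_{t-1}\subset\ring_t$, and define the cocycle
\[
\eta_t=\xi_t^{-1}\,d\eta_{t-1}\in K_t.
\]
Let $\omega_t$ be the coefficient of $\theta_t\cdots\theta_1$ in $\eta_t$.
The \emph{quantum Bezoutian} is
\[
\Omega=\omega_n\prod_{j=1}^n(Y_j^D;q^{-1})_D.
\]
\end{definition}

\begin{lemma}\label{lem:denominators}
The coefficient of $\prod_{j\in J}\theta_j$ in $\eta_t$ is a Laurent polynomial divided by $\prod_{j\in J,\,j\le t}(Y_j^D;q^{-1})_D$.
In particular, $\Omega$ is a Laurent polynomial.
\end{lemma}
\begin{proof}
We use induction on $t$.
The differential applies $T_j$ to the coefficient indexed by $J$ only when $j\notin J$.
This leaves the existing denominator unchanged, and it adds the factor $(Y_j^D;q^{-1})_D$ when $j\le t$.
In the Laurent polynomial ring $\xi_t$ is a prime that divides none of these factors.
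It therefore divides the numerator.
\end{proof}

\begin{example}
For the figure-eight knot we can take $Q=\left(\begin{smallmatrix}0&-1\\-1&0\end{smallmatrix}\right)$, $\beta=0$ and $D=1$.
Then
\[
\eta_1=\frac{X_1}{1-Y_1}\theta_1-\frac{X_1}{Y_1}\theta_2,\qquad
\Omega=\frac{X_1X_2}{Y_1Y_2}(X_1+Y_2-1),
\]
so $R=2$.
\end{example}

\subsection{Orthogonality}
At a root of unity of order $N$, the operators $T_j^N$ encode the classical gluing equations.
This lets us compare $\omega_n$ with their ordinary Bezoutian.

\begin{proof}[Proof of Theorem \ref{thm:orth}]
Specialize $q$ to $\e(\tau)$ and extend scalars to $\C$; the sequences \eqref{eq:ses} remain exact.
Let primes denote the quantities attached to $p'$.
For $F\in\ring_n$ put
\[
\Lambda(F)=\sum_{k,k'\in L/NL}\frac{f_\tau(k)}{f'_\tau(k')}\,F\bigl(X(k),X'(k')\bigr).
\]
No denominator vanishes, because $X_j(k)^{DN}=\e(a_j)\ne1$, and likewise for $p'$.
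The sum in the theorem equals $N^{-n}\Lambda(\omega_n)\,\mathcal N_\tau(a)/\mathcal N_\tau(a')$.
The two log-shapes have the same defect, and hence the same constants $\kappa_j$.
Therefore \eqref{eq:frec} gives $\Lambda(T_jF)=\Lambda(F)$.

The operator $T_j^N$ is multiplication by
\[
g_j=\Bigl(\frac{1-X_j^{DN}}{1-Y_j^{DN}}\Bigr)^{D}\prod_t(Y_t/X_t)^{ND^2Q_{jt}}.
\]
At each point $(X(k),X'(k'))$ we have $g_j=\e(D\lambda_j-D\lambda_j')=1$.
Setting $Y_t=X_t$ for $t=n,\dots,1$ in succession, we can write
\begin{equation}\label{eq:bezout}
g_j-1=\sum_t\xi_t\Gamma_{tj},\qquad\Gamma_{tj}\in\ring_t.
\end{equation}

Give $K_t$ a second differential $d'=\sum_j\theta_j(T_j^N-1)$.
This is multiplication by $\sum_{s\le t}\xi_s\sigma_s$, where $\sigma_s=\sum_j\Gamma_{sj}\theta_j$.
Thus in $K_t$ we have
\[
d'(\sigma_{t-1}\cdots\sigma_1)=\xi_t\,\sigma_t\cdots\sigma_1.
\]
The connecting maps for $d'$ therefore take $1$ to the class of $\sigma_n\cdots\sigma_1=\det(\Gamma)\,\theta_n\cdots\theta_1$.

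Let $S_j=1+T_j+\dots+T_j^{N-1}$, and let $S$ act on the coefficient of $\prod_{j\in J}\theta_j$ by $\prod_{j\in J}S_j$.
Then $Sd=d'S$ and $S\eta_0=1$, and $S$ commutes with the maps in \eqref{eq:ses}.
By naturality of connecting maps,
\[
S_1\cdots S_n\,\omega_n\equiv\det\Gamma\pmod{g_1-1,\dots,g_n-1}.
\]
Applying $\Lambda$ gives $N^n\Lambda(\omega_n)=\Lambda(\det\Gamma)$.

At a point where every $g_j$ equals $1$, equation \eqref{eq:bezout} shows that $\det\Gamma=0$ unless every $\xi_t$ vanishes.
Hence only pairs with $X(k)=X'(k')$ contribute.
If the shapes differ there are no such pairs.
If $p=p'$ they are the $N^n$ pairs with $k=k'$, and at each of them
\[
\Gamma_{tj}=Y_t\frac{\partial g_j}{\partial Y_t}=ND^2\Bigl(Q_{jt}+\frac{\delta_{jt}}{z_j-1}\Bigr).
\]
It follows that $N^{-n}\Lambda(\omega_n)=D^{2n}\det\bigl(Q+\diag\frac1{z_j-1}\bigr)$.
\end{proof}

\section{State integrals}
From now on the datum is positive.
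We replace the mirror sum in Theorem \ref{thm:orth} with an integral whose integrand obeys the same difference equations.

\subsection{The integrand}
Fix an integer $c\ge1$, a real number $\tau>1/c$, and a vector $\mu\in\C^n$.
Set
\[
\epsilon=c\tau-1,\qquad\tau'=\frac\tau{1-c\tau}=-\frac{1+\epsilon}{c\epsilon},\qquad q=\e(\tau),\qquad q'=\e(\tau').
\]
Let $\varphi_\epsilon$ be Faddeev's function, normalized as in Appendix \ref{app}.
For $w\in\C$ and $l\in\Z$ put
\[
\phi(w,l)=\prod_{\substack{0\le r,r'<c\\ r+r'\equiv l\ (\mathrm{mod}\ c)}}\varphi_\epsilon\Bigl(\frac{w-r\epsilon+r'}c\Bigr).
\]
This function is $c$-periodic in $l$, meromorphic in $w$, and holomorphic for $0<\re w<1$.
Each of the following two shifts changes just one factor of the product, so Lemma \ref{lem:faddeev}(1) gives
\begin{equation}\label{eq:phirec}
\frac{\phi(w+\epsilon,l+1)}{\phi(w,l)}=1-q\,\e\Bigl(\frac{w+l}c\Bigr),\qquad
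\frac{\phi(w+1,l-1)}{\phi(w,l)}=1-\e\Bigl(\frac{w/\epsilon-l}c\Bigr).
\end{equation}

For $w\in\C^n$ and $l\in L$, define $Y=\e((w+l)/cD)$ and
\[
G(w,l)=\e\Bigl(-\frac{w\cdot Qw+(\epsilon-1)\beta\cdot w}{2c\epsilon}-\frac{\mu\cdot w}\epsilon-\frac{l\cdot Ql+(2-c)\beta\cdot l}{2c}\Bigr)\prod_j\phi(w_j,l_j).
\]
By \eqref{eq:parity}, both depend only on $l$ modulo $cL$.
Write $v=(w+l)/c$.
Expanding the exponent and using \eqref{eq:phirec}, we find for $k\in L$ that
\begin{align}
\frac{G(w+\epsilon k,l+k)}{G(w,l)}&=\e\Bigl(-\frac\tau2k\cdot Qk-\frac{\tau-1}2\beta\cdot k-k\cdot(Qv+\mu)\Bigr)\prod_j(q\,\e(v_j);q)_{k_j},\label{eq:G1}\\
\frac{G(w-k,k)}{G(w,0)}&=\e\Bigl(\frac{\tau'}2k\cdot Qk+\frac{\tau'-1}2\beta\cdot k+k\cdot\frac{Qw+c\mu}{c\epsilon}\Bigr)\prod_j\frac1{(q'\e(w_j/c\epsilon);q')_{k_j}}.\label{eq:G2}
\end{align}
In \eqref{eq:G2} we used $\e(\beta\cdot k)=1$.

\subsection{Convergence and decay}
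Define $w^0\in\C^n$ and a tube $U$ around it by
\[
w_j^0=\frac{\arg\zeta_j+i\log|\zeta_j|}{2\pi},\qquad
U=\{w:|\re w_j-\re w_j^0|\le2D\epsilon\text{ for all }j\}.
\]
Thus $0<\re w_j^0<1/2$ and $\e(w_j^0)=1/\bar\zeta_j$.
It will be important that the constant in the next lemma does not depend on $c$.

\begin{lemma}\label{lem:convergence}
There is $\epsilon_0>0$, depending only on the datum, with the following property.
Suppose that $\epsilon<\epsilon_0$ and $c|\mu|<\epsilon_0$, and let $F$ be a coefficient of some $\eta_t$.
Then for fixed $X$ and $l$, the function $F(X,Y)G(w,l)$ is holomorphic on $U$ and decays exponentially there as $|\im w|\to\infty$.
\end{lemma}
\begin{proof}
Require $3D\epsilon_0<\min_j\re w^0_j$.
Then $G$ is holomorphic on $U$.
The denominators in Lemma \ref{lem:denominators} can vanish only where $w_j-s\epsilon\in\Z$ for some $0\le s<D$, so they are bounded away from zero on $U$.
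Hence $F=O(e^{C_1|\im w|/c})$, where $|\cdot|$ is the $\ell^1$ norm and $C_1$ depends only on the datum.

In the product defining $\phi$, each of $r$ and $r'$ takes every value from $0$ to $c-1$ once.
Lemma \ref{lem:faddeev}(2) therefore shows that on $U$ the function $\frac{c\epsilon}{2\pi}\log|G|$ differs by a bounded amount from
\[
\Bigl(Q\re w+\frac{\epsilon-1}2\beta+c\re\mu\Bigr)\cdot\im w-\sum_j\Bigl(\re w_j+\frac{\epsilon-1}2\Bigr)\min(\im w_j,0).
\]
By \eqref{eq:positive}, $Q\re w^0-\beta/2=-\arg\zeta''/2\pi$.
So, up to an error $O(\epsilon+c|\mu|)$, the coefficient of $|\im w_j|$ in this expression is
\[
-\frac{\arg\zeta_j''}{2\pi}\ \text{ if }\im w_j>0,\qquad
-\frac{\pi-\arg\zeta_j-\arg\zeta_j''}{2\pi}\ \text{ if }\im w_j<0.
\]
Both numerators are dihedral angles of the tetrahedron of shape $\zeta_j$.
Let $\vartheta>0$ be the smallest such angle.
Then
\[
\log|FG|\le-\frac{\vartheta-C_2(\epsilon+c|\mu|)}{c\epsilon}\,|\im w|+O(1),
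\]
with $C_2$ depending only on the datum.
It suffices to require $2C_2\epsilon_0<\vartheta$ as well.
\end{proof}

\begin{definition}
Write $\omega_n=\sum_{m\in\mathcal E}X^m\omega^{[m]}(q,Y)$.
Under the hypotheses of Lemma \ref{lem:convergence}, let $W^c(\tau,\mu)\in\C^{\mathcal E}$ be the vector with entries
\[
W_m^c(\tau,\mu)=\frac1{(-cD)^n\epsilon^{n/2}}\sum_{l\in L/cL}\int_{w^0+i\R^n}\omega^{[m]}(q,Y)\,G(w,l)\,dw,
\]
where each line is oriented upward.
\end{definition}

\begin{proposition}\label{prop:W}
Fix $c\ge1$.
\begin{enumerate}
\item The vector $W^c(\tau,0)$ is real-analytic in $\tau$ for $1/c<\tau<(1+\epsilon_0)/c$.
\item If $\epsilon\to0^+$ and $\mu=O(\epsilon)$, then $W^c(\tau,\mu)=O(e^{-V/(2\pi c\epsilon)})$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\epsilon$ be complex and close to a real value $\epsilon_1\in(0,\epsilon_0)$.
Integrate over the contour $w=w^0+i\sqrt{\epsilon/\epsilon_1}\,s$, $s\in\R^n$, which still avoids the poles.
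By Lemma \ref{lem:faddeev}(2), on each orthant $\log|G|$ is the real part of a quadratic polynomial in $w$, up to a uniformly bounded error.
The degree two part of this polynomial is $i/\epsilon$ times a real quadratic form.
Its terms of degree two in $s$ are therefore imaginary.
The terms of degree one in $s$ depend continuously on $\epsilon$, and so does the exponential growth rate of $\omega^{[m]}$.
Hence the decay in Lemma \ref{lem:convergence} persists uniformly for $\epsilon$ near $\epsilon_1$, and the integral is holomorphic in $\epsilon$ there.

(2) Combine Lemma \ref{lem:faddeev}(3) with the identity $\sum_{r'=0}^{c-1}\Li_2(\e((w+r')/c))=c^{-1}\Li_2(\e(w))$.
The shifts by $r\epsilon/c$ only affect the error term, because $\Li_2(\e(v))$ has derivative $O(1+|v|)$.
On the contour we obtain
\begin{gather*}
\log|G(w,l)|=-\frac{\re\Psi(w)}{c\epsilon}+O(1+|w|),\\
\Psi(w)=\pi i(w\cdot Qw-\beta\cdot w)+\frac1{2\pi i}\sum_j\Li_2(\e(w_j)).
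\end{gather*}
We have $\nabla\Psi=2\pi i(Qw-\beta/2)-\log(1-\e(w))$.
The complex conjugate of \eqref{eq:positive} says that this vanishes at $w^0$.
Its imaginary part there gives $2\pi(Q\re w^0-\beta/2)=\arg(1-1/\bar\zeta)$, and so
\[
\re\Psi(w^0)=\frac1{2\pi}\sum_j\mathrm D_2(1/\bar\zeta_j)=\frac V{2\pi}.
\]
The Hessian of $s\mapsto\re\Psi(w^0+is)$ is diagonal, with entries $2\pi\im\bigl(1/(1-\e(w_j))\bigr)$.
These are positive because $0<\re w_j^0<1/2$.
The function is therefore strictly convex, with a nondegenerate minimum at $s=0$.
Thus for some $\delta>0$,
\[
\re\Psi(w^0+is)\ge\frac V{2\pi}+\delta\min(|s|,|s|^2).
\]
Since $\omega^{[m]}=O(e^{C|s|})$ uniformly for small $\epsilon$, each integral is $O(\epsilon^{n/2}e^{-V/(2\pi c\epsilon)})$.
\end{proof}

\subsection{The reproducing formula}
For a log-shape $p$, set
\[
\ell(\alpha)=\frac{\Li_2(\e(\alpha))}{2\pi i}+\alpha\log(1-\e(\alpha)),\qquad
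\mathcal L(p)=\sum_j\ell(a_j)-\pi i\,a\cdot Qa-2\pi i\,\lambda\cdot a.
\]

\begin{theorem}\label{thm:reproducing}
Let $p$ be a log-shape of defect $\lambda$.
Let $\tau=P/N$ and $c\ge1$ satisfy $0<c\tau-1<\epsilon_0$ and $c|\lambda|/N<\epsilon_0$.
Put $N'=cP-N$, so that $\tau'=-P/N'$.
Then
\[
\sum_{m\in\mathcal E}W^c_m(\tau,\lambda/N)\,\inv_\tau(p;m)=\exp\Bigl(\frac{c\,\mathcal L(p)}{NN'}\Bigr)\,\inv_{\tau'}(p).
\]
\end{theorem}
\begin{proof}
Take $\mu=\lambda/N$, and note that $\epsilon=N'/N$.
We will remove the integrations one at a time by taking residues.
Put $w^*=ca/N$.
Choose real numbers $y_j$ within $\epsilon$ of $\re w_j^0$, with $y_j\notin\re w^*_j+\frac1N\Z$.

For $0\le t\le n$ define
\[
\Lambda_t(F)=\sum_{k\in L/NL}\ \sum_{l\in L/cL}\ \sum_{w_{t+1},\dots,w_n}\int f_\tau(k)\,F(X(k),Y)\,G(w,l)\,dw_1\cdots dw_t.
\]
For $j\le t$, the variable $w_j$ runs up the line $y_j+i\R$.
For $j>t$, it runs over the finitely many solutions of
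\begin{equation}\label{eq:box}
Y_j=X_j(k),\qquad y_j-D\epsilon<\re w_j<y_j.
\end{equation}
By the choice of $y_j$, no solution of $Y_j=X_j(k)$ lies on the boundary of this strip.
All of these points lie in $U$, so Lemma \ref{lem:convergence} justifies the contour shifts below.

Let $j\le t$.
By \eqref{eq:G1}, the move $(w,l)\mapsto(w-\epsilon De_j,l-De_j)$ divides $G$ by $\kappa_j\rho_j(Y)$.
It also multiplies $Y_j$ by $q^{-1}$.
Comparing with \eqref{eq:frec}, we see that the integrand of $\Lambda_t(T_jF)$ at $(k,w,l)$ is the integrand of $\Lambda_t(F)$ at $(k-De_j,\,w-\epsilon De_j,\,l-De_j)$.
After reindexing the sums, $\Lambda_t(T_jF)$ is therefore $\Lambda_t(F)$ with its $j$th line moved a distance $D\epsilon$ to the left.

By the definition of $\eta_t$, there are coefficients $F_j$ of $\eta_{t-1}$ such that
\[
\omega_t=(T_t-1)(\omega_{t-1}/\xi_t)+\sum_{j<t}\pm(T_j-1)(F_j/\xi_t).
\]
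For $j<t$ the function $GF_j/\xi_t$ is holomorphic in $w_j$ between the two lines, so $\Lambda_t$ kills the $j$th term of the sum.
The first term gives $-2\pi i$ times the sum of the residues in $w_t$ at the solutions of \eqref{eq:box}.
The residue of $1/\xi_t$ at each solution is $cD/2\pi i$.
Thus $\Lambda_t(\omega_t)=-cD\,\Lambda_{t-1}(\omega_{t-1})$, and so $\Lambda_n(\omega_n)=(-cD)^n\Lambda_0(1)$.
Moving the contour of $\Lambda_n$ back to $w^0+i\R^n$, we get
\begin{equation}\label{eq:half}
\frac{(N')^{n/2}}{\mathcal N_\tau(a)}\sum_mW^c_m(\tau,\lambda/N)\,\inv_\tau(p;m)=\Lambda_0(1).
\end{equation}

It remains to compute the finite sum $\Lambda_0(1)$.
The equations $Y=X(k)$ say that $w+l\equiv w^*+(1+\epsilon)k$ modulo $cL$.
Their solutions are
\[
w=w^*+\epsilon k-k',\qquad l\equiv k+k'\pmod{cL},\qquad k'\in L.
\]
The terms of $\Lambda_0(1)$ thus correspond to the pairs $(k,k')\in L\times L$ for which $w$ lies in the strips \eqref{eq:box}, taken modulo the pairs $(N\gamma,N'\gamma)$ with $\gamma\in L$.
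The strips have width $D\epsilon$, so each $k'$ has exactly one such $k$.
The terms are therefore indexed by $k'\in L/N'L$.
By \eqref{eq:G1} and \eqref{eq:G2}, the term with index $k'$ is
\[
f_\tau(k)\,G(w,l)=G(w^*-k',k')=G(w^*,0)\,f_{\tau'}(k').
\]
None of these points is a zero or pole of $G$, since the arguments of $\varphi_\epsilon$ there lie in $(a_j+\Z)/N$ and $a_j\notin\Z$.
Hence
\[
\Lambda_0(1)=G(w^*,0)\,\frac{(N')^{n/2}}{\mathcal N_{\tau'}(a)}\,\inv_{\tau'}(p).
\]
Finally, the exponential factor in $G(w^*,0)$ is
\[
\e\Bigl(-\frac{c\,a\cdot Qa}{2NN'}-\frac{c\,\lambda\cdot a}{NN'}-\frac{\beta\cdot a}{2N}+\frac{\beta\cdot a}{2N'}\Bigr).
\]
Together with Lemma \ref{lem:value}, this gives
\[
G(w^*,0)=\frac{\mathcal N_{\tau'}(a)}{\mathcal N_\tau(a)}\exp\Bigl(\frac{c\,\mathcal L(p)}{NN'}\Bigr).
\]
Substituting into \eqref{eq:half} completes the proof.
\end{proof}

\section{The volume is a lower bound}

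\subsection{Descendants}
\begin{proof}[Proof of Theorem \ref{thm:desc}]
Write $x=N/N'$, and apply Theorem \ref{thm:reproducing} with $c=1$ and $\tau=1+1/x$.
Then $\epsilon=1/x$ and $\tau'=-x-1$.
Since $|\lambda|/N\le|\lambda|\epsilon$, the hypotheses hold for large $x$.
By periodicity in $\tau$,
\[
\sum_{m\in\mathcal E}W^1_m(\tau,\lambda/N)\,\inv_{1/x}(p;m)=e^{\mathcal L(p)/NN'}\,\inv_{-x}(p).
\]
The exponential on the right tends to $1$.
By Proposition \ref{prop:W}(2), the coefficients on the left are $O(e^{-xV/2\pi})$.
\end{proof}

\subsection{Eliminating the descendants}
The left side of Theorem \ref{thm:reproducing} involves the same $R$ descendants for every $c$.
Because $\epsilon_0$ is independent of $c$, we can use $R+1$ values of $c$ at a single $\tau$.

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Translating $H$ does not change $H^+$.
We may therefore assume that $H$ consists of positive integers $c_0<\dots<c_R$ with $c_R/c_0<1+\epsilon_0$.
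Consider the nonempty open intervals
\[
I_t=\Bigl(\frac1{c_t},\ \frac{1+\epsilon_0}{c_R}\Bigr),\qquad I_0\subset I_1\subset\dots\subset I_R.
\]
By Proposition \ref{prop:W}(1), the vector $\mathbf w_t(\tau)=W^{c_t}(\tau,0)\in\C^R$ is real-analytic on $I_t$.

Let $t$ be the largest index such that $\mathbf w_t,\dots,\mathbf w_R$ are linearly dependent at every point of $I_t$.
Such an index exists, since $R+1$ vectors in $\C^R$ are always dependent.
Suppose first that $t<R$.
Then some maximal minor of the matrix $(\mathbf w_{t+1},\dots,\mathbf w_R)$ is not identically zero on $I_{t+1}$.
The point $1/c_t$ lies in the interior of $I_{t+1}$.
Hence the entries of this matrix are bounded near $1/c_t$, and the minor vanishes there to at most finite order.
By Cramer's rule, for $\tau$ slightly larger than $1/c_t$ we have
\begin{equation}\label{eq:relation}
\mathbf w_t(\tau)=\sum_{s>t}\gamma_s(\tau)\,\mathbf w_s(\tau),\qquad
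|\gamma_s(\tau)|\le(\tau-1/c_t)^{-C_3}\,|\mathbf w_t(\tau)|,
\end{equation}
for some constant $C_3$.
If $t=R$, then $\mathbf w_t=0$ and \eqref{eq:relation} holds with an empty sum.

Given a large rational $x$, put $\tau=x/(c_tx-1)$.
Then
\[
\tau-\frac1{c_t}=\frac1{c_t(c_tx-1)},\qquad
\frac1{c_t(c_t\tau-1)}=x-\frac1{c_t},\qquad
\frac\tau{1-c_s\tau}=-\frac x{(c_s-c_t)x+1}.
\]
By the first two equations and Proposition \ref{prop:W}(2),
\[
\gamma_s(\tau)=O\bigl(x^{C_3}e^{-xV/2\pi}\bigr).
\]
Now pair \eqref{eq:relation} with the vector $(\inv_\tau(p;m))_{m\in\mathcal E}$.
Since $p$ has defect zero, Theorem \ref{thm:reproducing} applies to every term and gives
\begin{equation}\label{eq:recurrence}
E_t\,\inv_{-x}(p)=\sum_{s>t}\gamma_s(\tau)\,E_s\,\inv_{-x/((c_s-c_t)x+1)}(p).
\end{equation}
Here $E_s=\exp\bigl(c_s\mathcal L(p)/(N(c_sP-N))\bigr)$, where $\tau=P/N$.
As $x\to\infty$ we have $N\to\infty$, so each $E_s$ tends to $1$.
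Each difference $c_s-c_t$ lies in $H^+$.
The theorem follows, with $C=C_3+1$.
\end{proof}

Notice that the coefficients $\gamma_s$ in \eqref{eq:recurrence} are the same for all holonomies.

\begin{proof}[Proof of Corollary \ref{cor:gaps}]
Let $S$ be the set in question.
For integers $N$, the number $\inv_{-N}(p)$ is a nonzero constant.
Theorem \ref{thm:volume} therefore shows that $S$ meets $H^+$ for every $H\subset d\Z$ with $R+1$ elements.

Suppose that $S$ missed arbitrarily long intervals of positive integers.
Given $h_0<\dots<h_t$ in $d\Z$, we could then choose a larger $h_{t+1}\in d\Z$ such that the interval $[h_{t+1}-h_t,\,h_{t+1}-h_0]$ misses $S$.
After $R$ steps we would have a set $H$ with $H^+\cap S=\emptyset$, a contradiction.
\end{proof}

\appendix
\section{Faddeev's quantum dilogarithm}\label{app}
For $\tau>0$ and $-\tau<\re v<1$, set
\[
\varphi_\tau(v)=\exp\Bigl(-\int_{\R+i0}\frac{e^{(v+\tau)s}}{(e^s-1)(e^{\tau s}-1)}\,\frac{ds}s\Bigr).
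\]
This is the function of \cite{Fad} after a change of variables.
The same formula defines it, holomorphically in $\tau$, for complex $\tau$ near the positive axis.
The following facts are standard; part (4) is due to Garoufalidis and Kashaev \cite{GK}.
We include proofs in order to fix the normalizations.

\begin{lemma}\label{lem:faddeev}
\leavevmode
\begin{enumerate}
\item The function $\varphi_\tau$ extends meromorphically to $\C$, with zeros and poles only in $\Z+\tau\Z$.
It satisfies
\[
\varphi_\tau(v+\tau)=(1-\e(v+\tau))\varphi_\tau(v),\qquad\varphi_\tau(v+1)=(1-\e(v/\tau))\varphi_\tau(v).
\]
\item In the region $|\re v|\le|\im v|$,
\[
\log\varphi_\tau(v)=
\begin{cases}
O(1)&\text{as }\im v\to+\infty,\\
\frac{\pi i}\tau\bigl(v+\frac{\tau-1}2\bigr)^2+O(1)&\text{as }\im v\to-\infty,
\end{cases}
\]
uniformly for complex $\tau$ near a given positive number.
\item As $\tau\to0^+$, uniformly for $\re v$ in a compact subset of $(0,1)$,
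\[
\log\varphi_\tau(v)=-\frac{\Li_2(\e(v))}{2\pi i\tau}+O(1+|v|).
\]
\item For $\tau=P/N>0$,
\[
\varphi_{P/N}(\alpha/N)=\frac{\Delta_{-N/P}(\alpha)}{\Delta_{P/N}(\alpha)}\exp\Bigl(\frac{\ell(\alpha)}{PN}\Bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $0<\re v<1$ we have
\begin{equation}\label{eq:polylog}
\int_{\R+i0}\frac{e^{vs}}{e^s-1}\frac{ds}s=-\log(1-\e(v)),\qquad
\int_{\R+i0}\frac{e^{vs}}{e^s-1}\frac{ds}{s^2}=\frac{\Li_2(\e(v))}{2\pi i}.
\end{equation}
For $\im v>0$ this follows by summing residues in the upper half-plane, and in general by analytic continuation.

(1) Taking the difference of the integrals at $v+\tau$ and $v$, or at $v+1$ and $v$, cancels one factor of the denominator.
Now apply \eqref{eq:polylog}.
The functional equations give the continuation.

(2) Move the line of integration slightly up if $\im v>0$, and slightly down if $\im v<0$.
In the second case the pole at $s=0$ contributes the stated quadratic plus a constant.
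This proves the claim on a closed vertical strip of width $1$.
The rest of the region is reached by $O(|\im v|)$ applications of the second functional equation.
In the upper region each factor is exponentially close to $1$.
In the lower region each factor equals $-\e(v/\tau)$ up to an exponentially small relative error, and this matches the change in the quadratic.

(3) For $|\im s|\le1$ and $\tau\le1$ we have
\[
\frac{e^{\tau s}}{e^{\tau s}-1}=\frac1{\tau s}+\frac12+O(\tau|s|).
\]
By \eqref{eq:polylog}, the first two terms contribute $-\Li_2(\e(v))/2\pi i\tau+\frac12\log(1-\e(v))$.
For the remainder, move the line to $\R+i$ or $\R-i$ according to the sign of $\im v$.
Both the resulting integral and the residue at $0$ are $O(\tau)$.

(4) Take $\im\alpha>0$ and sum the residues in the upper half-plane.
We use that $\frac1N\sum_{s=1}^{N-1}s\,u^s=1/(u-1)$ when $u^N=1$ and $u\ne1$.
The simple poles at $2\pi ik$ with $N\nmid k$ contribute
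\[
\sum_{N\nmid k}\frac{\e(k\alpha/N)}{k\,(\e(-kP/N)-1)}=-\log\Delta_{P/N}(\alpha)+\frac{N-1}{2N}\log(1-\e(\alpha))
\]
to the logarithm.
In the same way, the simple poles at $2\pi ik/\tau$ with $P\nmid k$ contribute
\[
\log\Delta_{-N/P}(\alpha)-\frac{P-1}{2P}\log(1-\e(\alpha)).
\]
The double poles at $2\pi iNk$ contribute
\[
\frac{\ell(\alpha)}{PN}+\frac{P-N}{2PN}\log(1-\e(\alpha)).
\]
The three displayed multiples of $\log(1-\e(\alpha))$ cancel.
The general case follows by analytic continuation.
\end{proof}

\begin{lemma}\label{lem:value}
Let $\tau=P/N$, and suppose that $N'=cP-N>0$.
Then
\[
\phi(c\alpha/N,0)=\frac{\Delta_{\tau'}(\alpha)}{\Delta_\tau(\alpha)}\exp\Bigl(\frac{c\,\ell(\alpha)}{NN'}\Bigr).
\]
\end{lemma}
\begin{proof}
The arguments of $\varphi_\epsilon$ in $\phi(cv,0)$ are $v$ and $v+1-r\tau$ for $0<r<c$.
Since $c\tau=1+\epsilon$,
\[
1+\sum_{r=1}^{c-1}e^{(1-r\tau)s}=\frac{(e^s-1)+e^{(\tau-\epsilon)s}(e^{\epsilon s}-1)}{e^{\tau s}-1}.
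\]
Adding the defining integrals and using this identity gives
\[
\phi(cv,0)=\varphi_\tau(v)\,\varphi_{\epsilon/\tau}(v/\tau).
\]
This holds for $0<\re v<1/c$, and hence everywhere.
At $v=\alpha/N$ the right side is $\varphi_{P/N}(\alpha/N)\,\varphi_{N'/P}(\alpha/P)$.
Apply Lemma \ref{lem:faddeev}(4) to both factors.
The result follows from $\Delta_{N'/P}=\Delta_{-N/P}$ and $\frac1{PN}+\frac1{PN'}=\frac c{NN'}$.
\end{proof}

\end{document}
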